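\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\HH}{{\cal H}}
\newcommand{\tw}{{\mathbf{tw}}}
\newcommand{\subw}{{\mathbf{subw}}}
\newcommand{\adw}{{\mathbf{adw}}}
\newcommand{\cn}{{\mathbf{cn}}}
\newcommand{\fn}{{\mathbf{fn}}}
\newcommand{\osc}{{\mathbf{osc}}}
\newcommand{\cost}{{\mathbf{cost}}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Approximating the Submodular Width of Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Submodular width, introduced by Marx (STOC'10), is the acyclicity parameter that determines on which classes of hypergraphs constraint satisfaction is fixed-parameter tractable. It is defined as a maximum over all submodular cost functions, and it is not witnessed by any single decomposition. We show that it can nevertheless be approximated within a factor $O(\sqrt{\log OPT})$ in expected polynomial time, and within a factor $O(\log OPT)$ deterministically, on arbitrary hypergraphs. The first ratio is the one obtained for treewidth by Feige, Hajiaghayi, and Lee (STOC'05). We also prove two tight combinatorial results. First, a hypergraph of adaptive width $k\geq 2$ has submodular width $O(k\sqrt{\log k})$, and this bound is attained. The previous bound in terms of $k$ alone was $O(k^4)$. Second, a hypergraph of submodular width $w$ contains, fractionally and with constant congestion, every bounded degree graph with up to $\Omega(w/\log w)$ vertices. In particular, submodular width satisfies an excluded grid theorem with a nearly quadratic bound, without any assumption of sparsity.
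\end{abstract}

\section{Introduction}

The difficulty of a constraint satisfaction problem (CSP), or of a conjunctive query, depends on how far its hypergraph is from being acyclic. Hypertree width \cite{GLS} and fractional hypertree width \cite{GM} are two measures of this distance. Since they are hard to compute, one wants to know how well they can be approximated and which substructures force them to be large. Fomin, Golovach, and Thilikos \cite{FGT} answered both questions for sparse hypergraphs. They showed that grids are the obstructions when the incidence graph is apex-minor-free, and gave a constant factor approximation when it excludes any fixed minor. For general hypergraphs of fractional hypertree width $k$, Marx \cite{MarxApprox} finds a decomposition of width $O(k^3)$ in polynomial time for fixed $k$. Korchemna et al.\ \cite{KLSSX} find one of width $O(k\log n\log k)$ in polynomial time, where $n$ is the number of vertices.

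The boundary of tractability, however, is given by a different parameter. Marx introduced \emph{adaptive width} \cite{MarxTruth} and \emph{submodular width} \cite{Marx}, in which the tree decomposition may depend on a modular, respectively submodular, cost function. He proved that CSP on a recursively enumerable class of hypergraphs is fixed-parameter tractable exactly when the class has bounded submodular width. His hardness proof assumed the Exponential Time Hypothesis, and Lanzinger \cite{LanFPT} recently showed that ${\sf FPT}\neq{\sf W[1]}$ suffices. Submodular width is also the exponent in the running time of the query evaluation algorithm PANDA \cite{PANDA}.

Much less is known about this parameter than about its predecessors. Lanzinger \cite{LanCuts} names as fundamental gaps the lack of methods to check or certify it and its unknown exact relation to adaptive width. Exact values have been computed for small graphs by mixed integer programming \cite{BG}. Fractional hypertree width exceeds adaptive width $k$ by a factor $O(\log n\log k)$ at most \cite{LanFPT}, so the algorithm of \cite{KLSSX} approximates submodular width within a factor polylogarithmic in $n$. The dependence on $n$ is inherent in this approach, because there are classes of bounded submodular width and unbounded fractional hypertree width \cite{MarxTruth,Marx}. To our knowledge, the literature has no polynomial time algorithm that approximates submodular width within any function of the optimum. On the structural side, the arguments of \cite{Marx} lose a fourth power, both in comparing the two widths and in embedding graphs into hypergraphs.

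\medskip
\noindent\textbf{Our results.}
Our main result, Theorem~\ref{thm:alg}, is an $O(\sqrt{\log OPT})$-approximation of submodular width and of adaptive width on all hypergraphs. The algorithm is always correct and runs in expected polynomial time. A deterministic variant has ratio $O(\log OPT)$. On graphs both parameters are within a constant factor of treewidth. Hence the result extends the theorem of Feige et al.\ \cite{FHL}, and a better ratio would improve theirs. A constant ratio is impossible unless ${\sf P}={\sf NP}$, by a recent result of Bonnet \cite{Bonnet}.

Our second result determines the largest possible gap between the two widths. We prove that
\[
\subw(\HH)=O\Big(\adw(\HH)\sqrt{\log (2\,\adw(\HH))}\Big)
\]
and that this is best possible (Theorems~\ref{thm:sandwich} and~\ref{thm:cube}). The upper bound and the algorithm apply equally to the normal, linear, and entropic widths, which lie between these two parameters and which were separated from each other in \cite{LMS}.

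Our third result, Theorem~\ref{thm:grid}, describes the obstructions. If $\subw(\HH)=w$, then every bounded degree graph with up to $\Omega(w/\log w)$ vertices has a fractional embedding of constant congestion in $\HH$. The logarithm is necessary. In particular, $\HH$ contains a grid of side $\Omega(\sqrt{w/\log w})$ in this sense, and conversely a grid of side $t$ forces width $\Omega(t)$. It follows, with no complexity assumption, that CSP on $\HH$ is at least as hard as binary CSP on any of these graphs, up to a constant factor in the exponent.

All upper bounds on the width go through \emph{fractional cuts}, which are functions from the hyperedges to $[0,1]$. Submodular width is small if every probability distribution on the hyperedges is split by a cheap fractional cut. To prove this we use the marginal costs and the rounding idea of Marx \cite{Marx}. For a single distribution, we find a cut with the tools of Leighton and Rao \cite{LR} and of Arora, Rao, and Vazirani \cite{ARV}, applied to a net whose size does not depend on $n$. The main new step of the algorithm is that polynomially many distributions suffice to test all of them (Lemma~\ref{lem:search}).

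\section{Definitions and preliminaries}

\subsection{Basic definitions}

Throughout, $\HH=(V,E)$ is a finite nonempty hypergraph with $m$ hyperedges, without empty hyperedges or isolated vertices. The set of hyperedges containing $v$ is $E(v)$. Logarithms are binary, and hidden constants are absolute unless stated otherwise.

In the \emph{primal graph} of $\HH$, two distinct vertices are adjacent if some hyperedge contains both. Paths, connected sets, components, and the open neighborhood $N(C)$ of a set $C$ refer to this graph. A single vertex is a path. For $e,e'\in E$, an \emph{$(e,e')$-path} is a path that starts in $e$ and ends in $e'$. A connected set meeting $e$ and $e'$ contains an $(e,e')$-path, and a shortest such path has at most two vertices in every hyperedge. If two connected sets meet a common hyperedge, then their union is connected.

A \emph{weighting} is a function $s\colon E\to\mathbb{R}_{\geq0}$. We write $s(F)=\sum_{e\in F}s(e)$ and $\hat s(v)=s(E(v))$. The \emph{size} of $s$ is $|s|=s(E)$. A \emph{distribution} is a weighting of size~1.

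\subsection{Submodular width and adaptive width}

A \emph{tree decomposition} $(T,\chi)$ of $\HH$ assigns a bag $\chi(t)\subseteq V$ to each node $t$ of a tree $T$, so that every hyperedge lies in a bag and the bags containing any given vertex form a subtree. These are exactly the tree decompositions of the primal graph.

A \emph{cost function} is a monotone submodular function $b\colon 2^V\to\mathbb{R}$ with $b(\emptyset)=0$ and $b(e)\leq1$ for all $e\in E$. Submodularity means that $b(v\mid X)=b(X\cup\{v\})-b(X)$ does not increase when $X$ grows. The \emph{$b$-width} of $\HH$ is the minimum of $\max_t b(\chi(t))$ over all tree decompositions. The \emph{submodular width} $\subw(\HH)$ is the supremum of the $b$-width over all cost functions. The \emph{adaptive width} $\adw(\HH)$ is the supremum over the \emph{modular} cost functions, those of the form $\mu(X)=\sum_{v\in X}\mu(v)$.

We have $1\leq\adw(\HH)\leq\subw(\HH)\leq m$. For a graph $G$, the function $|X|/2$ is a cost function, and therefore $(\tw(G)+1)/2\leq\adw(G)\leq\subw(G)\leq\tw(G)+1$.

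\subsection{Separated sets}

By a \emph{metric} we always mean a pseudometric with values in $[0,1]$, so distinct points may be at distance zero. A metric $d$ is \emph{spherical} if there are unit vectors $z_x$ with $d(x,y)=\|z_x-z_y\|^2/4$. A metric on $n$ points is \emph{spread} if its average over the $n^2$ ordered pairs is at least $1/16$.

\begin{proposition}[{\cite[Theorem 1]{ARV}}]\label{prop:arv}
There is a constant $a>0$ such that every spread spherical metric on $n$ points has two sets of at least $an$ points each at distance at least $a/\sqrt{\log n}$. They can be found in randomized polynomial time.
\end{proposition}

The output can be checked, so repetition finds such sets in expected polynomial time. The next lemma is the ball growing argument of \cite{LR}, in the form we need.

\begin{lemma}\label{lem:lr}
In every spread metric on $n$ points one can find, in polynomial time, two sets of at least $n/64$ points each at distance at least $\Delta=1/(128\log n)$.
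\end{lemma}

\begin{proof}
If a ball of radius $1/64$ misses $qn$ points, then the average distance is at most $1/32+2q$, so $q\geq1/64$. Hence, if some ball of radius $1/128$ has at least $n/6$ points, we take this ball and the complement of the concentric ball of radius $1/64$.

Otherwise repeat the following while points remain. Pick a remaining point, and let $B_j$ be the set of remaining points within distance $j\Delta$ of it. Take the least $j\geq0$ with $|B_{j+1}|\leq2|B_j|$, record $B_j$, and delete $B_{j+1}$. Since $j\leq\log n$, each recorded set has fewer than $n/6$ points. These sets are at pairwise distance at least $\Delta$ and contain at least $n/2$ points in total. So they can be divided into two groups with at least $n/6$ points each.
\end{proof}

We fix a rational $a\leq1/128$ for which Proposition~\ref{prop:arv} holds, and put $\eps=a/2$.

\subsection{Fractional cuts}

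A \emph{fractional cut}, or simply a \emph{cut}, is a function $f\colon E\to[0,1]$. Its oscillation at a vertex $v$ is
\[
\osc_f(v)=\max_{e\in E(v)}f(e)-\min_{e\in E(v)}f(e).
\]
A weighting $s$ \emph{covers} $f$ if $\osc_f(v)\leq\hat s(v)$ for every $v\in V$. The \emph{order} of $f$ is the least size of a weighting that covers it. Such a weighting can be found by linear programming.

\begin{lemma}\label{lem:calc}
Let $s$ cover a cut $g$ and let $r$ cover a cut $h$.
\begin{itemize}
\item[i)] If $\psi\colon[0,1]\to[0,1]$ is $L$-Lipschitz, then $Ls$ covers $\psi\circ g$.
\item[ii)] Let $s'$ be obtained from $s$ by setting it to zero wherever $h$ is zero. Then $s'+r$ covers the product $gh$.
\end{itemize}
\end{lemma}

\begin{proof}
The first claim is immediate. For the second, let $v\in V$. If $h$ is positive on $E(v)$, then $\osc_{gh}(v)\leq\osc_g(v)+\osc_h(v)\leq \hat s'(v)+\hat r(v)$. Otherwise $0\leq gh\leq h\leq\osc_h(v)\leq\hat r(v)$ on $E(v)$.
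\end{proof}

A cut $f$ \emph{splits} a distribution $\pi$ if $\pi(\{f=0\})\geq\eps$ and $\pi(\{f=1\})\geq\eps$. A distribution is \emph{diffuse} if $\pi(e)<\eps$ for every $e\in E$. The \emph{cut number} $\cn(\HH)$ is the least $K\geq1$ such that every diffuse distribution is split by a cut of order at most $K$. Every diffuse distribution is split by some $0/1$-valued cut, so $\cn(\HH)\leq m$.

\section{Sandwiching submodular width by adaptive width}

\subsection{From cuts to tree decompositions}

Fix a cost function $b$. An \emph{ordered set} is a set $Z\subseteq V$ with a linear order. Following Marx \cite[Section~5]{Marx}, we put
\[
\cost_Z(v)=b\big(v\mid\{u\in Z\colon u\text{ is adjacent to $v$ and precedes }v\}\big),
\qquad \cost(Z)=\sum_{v\in Z}\cost_Z(v).
\]
These numbers are nonnegative. Expanding $b(Z)$ and $b(e\cap Z)$ as telescoping sums and using submodularity, we get
\begin{equation}\label{eq:cost}
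b(Z)\leq\cost(Z),\qquad\qquad \sum_{v\in e\cap Z}\cost_Z(v)\leq b(e\cap Z)\leq1\quad\text{for all }e\in E.
\end{equation}

For a cut $f$ and $t\in[0,1)$, let $S_t$ be the set of vertices that lie both in a hyperedge with $f\leq t$ and in a hyperedge with $f>t$. The next lemma adapts the rounding of fractional separators from \cite{Marx}.

\begin{lemma}\label{lem:round}
If $s$ covers $f$, then there are $t\in[0,1)$ and an ordered set $Y\supseteq S_t$ with $\cost(Y)\leq24|s|$.
\end{lemma}

\begin{proof}
Let $U=\{v\colon\osc_f(v)>0\}$. For $v\in U$, let $p(v)$ be the minimum of $f$ on $E(v)$, and let $\ell(v)$ be the integer power of two with $\osc_f(v)\leq\ell(v)<2\,\osc_f(v)$. Call $\lfloor p(v)/\ell(v)\rfloor$ the \emph{index} of $v$. Adjacent vertices $u,v\in U$ share a hyperedge, so
\begin{equation}\label{eq:step}
|p(u)-p(v)|\leq\max\{\ell(u),\ell(v)\}.
\end{equation}
Order $U$ by decreasing $\ell$, putting even indices before odd ones among vertices with equal $\ell$. Let $Y_t$ be the smallest set that contains $S_t$ and, with each vertex, all its earlier neighbors in $U$. With the order inherited from $U$, we have $\cost_{Y_t}(u)=\cost_U(u)$ for $u\in Y_t$.

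Let $u\in Y_t$. There is a sequence $v_0,\dots,v_q=u$ in which $v_0\in S_t$ and each vertex is an earlier neighbor of the previous one. Along it $\ell$ does not decrease. Consider a maximal segment on which $\ell$ has a constant value $\lambda$. By \eqref{eq:step}, a step inside the segment changes the index by at most one. A change must go from an odd index to an even one, so it happens at most once. Thus $p$ changes by at most $2\lambda$ across the segment. The step entering the segment changes $p$ by at most $\lambda$, and for the first segment we have $|p(v_0)-t|\leq\lambda$ instead. Summing over the segments gives
\[
|p(u)-t|\leq 3\big(\ell(u)+\ell(u)/2+\cdots\big)\leq12\,\hat s(u).
\]
So the values of $t$ with $u\in Y_t$ form a set of measure at most $24\,\hat s(u)$. By \eqref{eq:cost},
\[
\int_0^1\cost(Y_t)\,dt\leq24\sum_{u\in U}\hat s(u)\,\cost_U(u)
=24\sum_{e\in E}s(e)\sum_{u\in e\cap U}\cost_U(u)\leq24|s|.\qedhere
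\]
\end{proof}

We now run the recursion of Robertson and Seymour \cite{RS} on ordered sets.

\begin{lemma}\label{lem:upper}
For every hypergraph $\HH$, $\subw(\HH)\leq(50/\eps)\cdot\cn(\HH)$.
\end{lemma}

\begin{proof}
Let $K=\cn(\HH)$ and $L=25K/\eps$, and fix a cost function $b$.

\smallskip
\noindent{\em Claim.} For every ordered set $Z$ there is an ordered set $Y$ with $\cost(Y)\leq24K$ such that $\sum_{v\in Z\cap D}\cost_Z(v)\leq(1-\eps)\,\cost(Z)$ for every connected set $D\subseteq V-Y$.

\smallskip
If $\cost(Z)=0$, take $Y=\emptyset$. Otherwise choose $e_v\in E(v)$ for each $v\in Z$, and define a distribution by $\pi(e)=\sum_{v\colon e_v=e}\cost_Z(v)/\cost(Z)$. If $\pi(e)\geq\eps$ for some $e$, take $Y=e$, which has cost at most 1 by \eqref{eq:cost}. If $\pi$ is diffuse, it is split by a cut $f$ of order at most $K$, and we take $Y\supseteq S_t$ from Lemma~\ref{lem:round}. As $D$ is connected and avoids $S_t$, either all hyperedges meeting $D$ have $f\leq t$ or all have $f>t$. In both cases their $\pi$-measure is at most $1-\eps$. This proves the claim.

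Let $C$ be a nonempty connected set and $Z\supseteq N(C)$ an ordered set with $\cost(Z)\leq L$. We show by induction on $|C|$ that the primal graph on $C\cup N(C)$ has a tree decomposition whose root bag contains $N(C)$ and whose bags have $b$-value at most $2L$. Applying this to the components of $\HH$ with $Z=\emptyset$ proves the lemma.

Take $Y$ from the claim. If $Y\cap C=\emptyset$, append a vertex of $C$ to $Y$. Now $\cost(Y)\leq25K=\eps L$. The root bag is $B=N(C)\cup(Y\cap C)$, and $b(B)\leq b(Z)+b(Y)\leq2L$.

Let $C'$ be a component of $C-Y$, and let $D$ be the component of $V-Y$ containing it. Then $N(C')\subseteq B$. Let $Z'$ consist of $Y$ followed by $Z\cap D$, each part in its own order. A vertex of $N(C')-Y$ lies in $N(C)\cap D$, so $N(C')\subseteq Z'$. Every neighbor of a vertex $v\in Z\cap D$ lies in $Y\cup D$. Hence the earlier neighbors of $v$ in $Z$ also precede it in $Z'$, and $\cost_{Z'}(v)\leq\cost_Z(v)$. It follows that $\cost(Z')\leq\eps L+(1-\eps)L=L$. We apply induction to each pair $(C',Z')$ and attach the roots of the resulting decompositions to $B$.
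\end{proof}

\subsection{From metrics to cuts}

A weighting $s$ \emph{covers} a metric $d$ on $E$ if $d(e,e')\leq\hat s(v)$ whenever $v\in e\cap e'$. For a distribution $\pi$, let $d(\pi)=\sum_{e,e'}\pi(e)\pi(e')d(e,e')$. The bounds in the next lemma do not depend on the size of $\HH$.

\begin{lemma}\label{lem:net}
Let $k\geq2$, let $d$ be a metric on $E$ covered by a weighting $s$ of size at most $k$, and let $d(\pi)\geq1/9$. Then $\pi$ is split by a cut of order $O(k\log k)$, which can be found in polynomial time. If $d$ is spherical, then $\pi$ is split by a cut of order $O(k\sqrt{\log k})$, which can be found in expected polynomial time.
\end{lemma}

\begin{proof}
Let $\Lambda(x)$ be $\log x$ in the general case and $\sqrt{\log x}$ in the spherical case. Let $r=c/\lceil\Lambda(k)\rceil$, where the rational constant $c\leq1/1000$ is chosen below. We find a cut that splits $\pi$ and is covered by $s/r$.

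Call a vertex \emph{short} if $\hat s(v)<r$. Join two hyperedges if they share a short vertex, and call the components of this graph on $E$ \emph{clusters}. The indicator function of any union of clusters is covered by $s/r$. A cluster is \emph{wide} if its diameter under $d$ exceeds $2r$. A cluster that is not wide is \emph{heavy} if its $\pi$-measure is at least $0.01$, and \emph{light} otherwise. If the light clusters have total measure at least $0.01$, then some union of them has measure between $0.01$ and $0.02$, and its indicator splits $\pi$. So assume that their total measure is less than $0.01$.

Let $e$ lie in a wide cluster. We claim that the ball of radius $2r$ around $e$ has $s$-weight at least $r/2$. The cluster contains some $e'$ with $d(e,e')>r$. Take a shortest $(e,e')$-path consisting of short vertices. By the triangle inequality, the sum of $\hat s$ along it exceeds $r$. Hence it has an initial segment on which this sum is between $r$ and $2r$. Every hyperedge meeting the segment is within distance $2r$ of $e$ and contains at most two vertices of the segment. The claim follows.

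Choose a maximal set of hyperedges from wide clusters with pairwise distances greater than $4r$. By the claim it has at most $2k/r$ elements. Add one hyperedge from each heavy cluster, and call the resulting set $R$. Then $|R|\leq2k/r+100$. Assign each hyperedge outside the light clusters to an element of $R$ within distance $4r$, and let $w_x$ be the measure assigned to $x\in R$.

Put $M=100|R|$, and form a metric space with $\lfloor Mw_x\rfloor$ copies of each $x\in R$. It has $n$ points, where $0.98M\leq n\leq M$, and it is spherical if $d$ is. The measure giving mass $1/M$ to each copy arises from $\pi$ by discarding mass at most $0.02$ and moving the rest by at most $4r$. So the average distance between copies is at least $1/9-0.04-8r\geq1/16$. Lemma~\ref{lem:lr} or Proposition~\ref{prop:arv} gives two sets of at least $an$ copies each, at distance at least $a/\Lambda(n)$. Since $\Lambda(n)=O(\Lambda(k)\log(1/c))$, a sufficiently small absolute constant $c$ ensures that $a/\Lambda(n)\geq9r$.

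Let $A$ and $B$ consist of the hyperedges assigned to elements of $R$ that have a copy in the first set and in the second set, respectively. Then $d(A,B)\geq r$, and both sets have measure at least $an/M\geq\eps$. The cut $f(e)=\min\{1,d(e,A)/r\}$ is as required.
\end{proof}

\subsection{Metrics from adaptive width}

The minimax step in the next proof was used by Lanzinger \cite{LanFPT} for fractional balanced separators. We apply it to bipartitions of $E$, which makes the resulting metric spherical.

\begin{lemma}\label{lem:minimax}
For every diffuse distribution $\pi$ there is a spherical metric $d$ on $E$ with $d(\pi)\geq3/8$ that is covered by a weighting of size at most $\adw(\HH)$.
\end{lemma}

\begin{proof}
Call $F\subseteq E$ \emph{balanced} if $1/4\leq\pi(F)\leq3/4$. Let $\partial F$ be the set of vertices lying both in a hyperedge of $F$ and in a hyperedge of $E-F$.

Let $\mu$ be a modular cost function, and take a tree decomposition $(T,\chi)$ whose bags have $\mu$-value at most $\adw(\HH)$. Assign every hyperedge to a node whose bag contains it. There is a node $t$ such that each component of $T-t$ receives measure at most $1/2$. Group the hyperedges according to these components, and let each hyperedge assigned to $t$ form its own group. All groups have measure at most $1/2$, so some union $F$ of groups is balanced. Since $\partial F\subseteq\chi(t)$, we have $\mu(\partial F)\leq\adw(\HH)$.

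The modular cost functions form a polytope. By the minimax theorem, there is a random balanced set $F$ such that $\sum_v\mu(v)\Pr[v\in\partial F]\leq\adw(\HH)$ for all of them. By linear programming duality, some weighting $s$ of size at most $\adw(\HH)$ has $\hat s(v)\geq\Pr[v\in\partial F]$ for all $v$.

Let $d(e,e')$ be the probability that $F$ contains exactly one of $e$ and $e'$. Then $s$ covers $d$, and $d(\pi)\geq2\cdot\frac14\cdot\frac34$. To see that $d$ is spherical, give $z_e$ one coordinate for each balanced set $F_0$, equal to $\sqrt{\Pr[F=F_0]}$ if $e\in F_0$ and to its negative otherwise.
\end{proof}

Lemmata~\ref{lem:minimax} and~\ref{lem:net} bound the cut number, and Lemma~\ref{lem:upper} then gives the following.

\begin{theorem}\label{thm:sandwich}
If $\HH$ has adaptive width $k$, then $k\leq\subw(\HH)=O\big(k\sqrt{\log(2k)}\big)$.
\end{theorem}

\subsection{Cube-connected cliques}

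The matching example uses the gap between the edge expansion and the vertex expansion of the hypercube. Let $\HH_q$ have vertex set $\{0,1\}^q\times\{1,\dots,q\}$. Its hyperedges are the sets $K_x=\{x\}\times\{1,\dots,q\}$ and the pairs $\{(x,i),(y,i)\}$, where $x$ and $y$ differ exactly in coordinate $i$.

\begin{theorem}\label{thm:cube}
We have $\adw(\HH_q)=O(2^q/q)$ and $\subw(\HH_q)=\Omega(2^q/\sqrt q)$. Hence the upper bound of Theorem~\ref{thm:sandwich} is tight up to a constant factor.
\end{theorem}

\begin{proof}
The function $b(X)=\frac12|\{x\colon X\cap K_x\neq\emptyset\}|$ is a cost function. Contracting each $K_x$ turns a tree decomposition of $\HH_q$ into one of the $q$-dimensional hypercube, whose treewidth is $\Theta(2^q/\sqrt q)$ \cite{CK}. This gives the lower bound.

Let $\mu$ be a modular cost function. Consider a subcube $Q$ of dimension $j\geq1$. Since $\mu(K_x)\leq1$ for all $x$, one of its $j$ free coordinates $i$ satisfies $\mu(Q\times\{i\})\leq2^j/j$. Select the set $Q\times\{i\}$, halve $Q$ along coordinate $i$, and continue in both halves. Starting from the whole cube, this produces a binary tree. Let the bag of a node be the union of the sets selected at it and at its ancestors.

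Every vertex is selected exactly once, so its bags form a subtree. The two vertices of a pair are selected together, and $K_x$ lies in the bag of the leaf $\{x\}$. Thus we have a tree decomposition, and its bags have $\mu$-value at most $\sum_{j=1}^q2^j/j=O(2^q/q)$.
\end{proof}

\section{Grids in hypergraphs of large submodular width}

\subsection{Routings}

A \emph{partial routing} of a distribution $\pi$ gives nonnegative weights to triples $(e,e',P)$, where $P$ is an $(e,e')$-path, so that each ordered pair $(e,e')$ receives total weight at most $\pi(e)\pi(e')$. Its \emph{value} is the sum of all weights. Its \emph{load} is the maximum, over $y\in E$, of the total weight of the triples whose path meets $y$. A \emph{routing} is a partial routing of value 1. We regard it as a random triple in which $e$ and $e'$ are independent with law $\pi$.

The \emph{flow number} $\fn(\HH)$ is the reciprocal of the least load of a routing of any distribution. The minimum exists by compactness, and $1\leq\fn(\HH)\leq m$. In this section we twice use Valiant's device of routing through a random intermediate point \cite{Valiant}.

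\begin{lemma}\label{lem:twohop}
Every partial routing of value at least $7/8$ has load at least $1/(8\,\fn(\HH))$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the load, and write the weight of the pair $(e,x)$ as $\pi(e)q_e(x)$, where $0\leq q_e(x)\leq\pi(x)$. Call $e$ \emph{good} if $\pi(e)>0$ and $\sum_xq_e(x)\geq3/4$. The good hyperedges have measure at least $1/2$. Let $\pi'\leq2\pi$ be $\pi$ conditioned on them.

Draw $e$ and $e'$ independently from $\pi'$. We have
\[
\sum_x\min\{q_e(x),q_{e'}(x)\}\geq\sum_x\big(q_e(x)+q_{e'}(x)-\pi(x)\big)\geq1/2.
\]
Draw $x$ with probability proportional to $\min\{q_e(x),q_{e'}(x)\}$. Then draw an $(e,x)$-path and an $(e',x)$-path, each in proportion to its weight. A given pair occurs as $(e,x)$ with probability at most $2\pi(e)\cdot2q_e(x)$, which is four times its weight. So the first path meets a given hyperedge with probability at most $4\lambda$, and so does the second. Their union contains an $(e,e')$-path. We obtain a routing of $\pi'$ with load at most $8\lambda$.
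\end{proof}

\begin{lemma}\label{lem:flow}
If $\fn(\HH)=\varphi$, then $\subw(\HH)=O(\varphi\log(2\varphi))$.
\end{lemma}

\begin{proof}
Let $k=9\varphi$ and let $\pi$ be diffuse. By Lemma~\ref{lem:twohop}, the largest value of a partial routing of $\pi$ with load at most $1/k$ is less than $7/8$. By linear programming duality, there are a weighting $s$ and numbers $y(e,e')\geq0$ such that
\[
|s|/k+\sum_{e,e'}\pi(e)\pi(e')y(e,e')<7/8,
\]
and the hyperedges meeting any $(e,e')$-path have $s$-weight at least $1-y(e,e')$. In particular, $|s|\leq k$.

Put $d(e,e)=0$. For $e\neq e'$, let $d(e,e')$ be the minimum of 1 and of the sums $\sum_{v\in P}\hat s(v)$ over all $(e,e')$-paths $P$. This is a metric covered by $s$, and $d(e,e')\geq1-y(e,e')$ for $e\neq e'$. Therefore $d(\pi)\geq1/8-\sum_e\pi(e)^2\geq1/8-\eps\geq1/9$. Lemma~\ref{lem:net} gives $\cn(\HH)=O(k\log k)$, and we apply Lemma~\ref{lem:upper}.
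\end{proof}

\subsection{Fractional embeddings}

A \emph{fractional embedding} of a graph $G$ in $\HH$ consists of a hyperedge $x_u$ for each vertex $u$ of $G$, and a random $(x_u,x_{u'})$-path $R_{uu'}$ for each edge $uu'$. Its \emph{congestion} is
\[
\max_{y\in E}\sum_{uu'\in E(G)}\Pr[R_{uu'}\text{ meets }y].
\]
An optimal routing may give every hyperedge only a tiny share of the traffic. To embed a graph, we need many individual hyperedges that can each send a whole unit of flow. For graphs, terminals of this kind were constructed by Chekuri, Khanna, and Shepherd \cite{CKS}. We obtain them from the optimality of the routing.

\begin{lemma}\label{lem:embed}
Every graph $G$ with $n$ vertices and maximum degree $D$ has a fractional embedding in $\HH$ of congestion at most $18D\lceil n/\fn(\HH)\rceil$.
\end{lemma}

\begin{proof}
Let $\varphi=\fn(\HH)$, and take a routing of load $1/\varphi$ of a distribution $\pi$. While some hyperedge is met by paths of remaining total weight at least $1/(9\varphi)$, record it as a \emph{terminal} and remove weight exactly $1/(9\varphi)$ from these paths. By Lemma~\ref{lem:twohop}, the partial routing left at the end has value less than $7/8$. So we have recorded terminals $\tau_1,\dots,\tau_p$, not necessarily distinct, with $p>9\varphi/8$.

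The weight removed in step $i$, multiplied by $9\varphi$, defines a random triple $(e_i,e_i',P_i)$ whose path meets both $\tau_i$ and $e_i$. Draw $z$ from $\pi$ independently, and draw an $(e_i,z)$-path $Q_i$ from the original routing conditioned on the pair $(e_i,z)$. The set $W_i=P_i\cup Q_i$ is connected and meets $\tau_i$ and $z$.

Fix $y\in E$. The removed weights add up to at most the original ones. Hence $\sum_i\Pr[P_i\text{ meets }y]\leq9$, and $\sum_i\Pr[e_i=e]\leq9\varphi\,\pi(e)$ for every $e$. The latter inequality implies $\sum_i\Pr[Q_i\text{ meets }y]\leq9$. Thus
\[
\sum_{i=1}^p\Pr[W_i\text{ meets }y]\leq18.
\]
Assign the vertices of $G$ to the indices $1,\dots,p$, at most $\lceil n/\varphi\rceil$ to each, and put $x_u=\tau_i$ if $u$ has index $i$. For an edge whose ends have indices $i$ and $j$, draw $W_i$ and $W_j$ with the same $z$. Their union is connected, so it contains a $(\tau_i,\tau_j)$-path. Each index is used by at most $D\lceil n/\varphi\rceil$ ends of edges, and the bound follows.
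\end{proof}

\begin{theorem}\label{thm:grid}
There is a constant $C$ such that the following holds for every hypergraph $\HH$ of submodular width $w\geq2$.
\begin{itemize}
\item[i)] Every graph with $n$ vertices and maximum degree $D$ has a fractional embedding in $\HH$ of congestion at most $18D\lceil Cn(\log w)/w\rceil$. In particular, the $(t\times t)$-grid has one of congestion at most $72$ whenever $t^2\leq w/(C\log w)$.
\item[ii)] If a graph $G$ with at least one edge has a fractional embedding in $\HH$ of congestion $c$, then $\tw(G)+1\leq4c\cdot\adw(\HH)\leq4cw$.
\end{itemize}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:flow}, $\fn(\HH)=\Omega(w/\log w)$, so i) follows from Lemma~\ref{lem:embed}.

For ii), we may assume that $G$ has no isolated vertices and that every path used has at most two vertices in each hyperedge. Then $\mu(v)=\frac1{2c}\sum_{uu'}\Pr[v\in R_{uu'}]$ defines a modular cost function. Take a tree decomposition $(T,\chi)$ of $\HH$ whose bags have $\mu$-value at most $\adw(\HH)$, and choose nodes $t_u$ with $x_u\subseteq\chi(t_u)$. Say that an edge $uu'$ \emph{passes} the nodes on the path of $T$ from $t_u$ to $t_{u'}$. If it passes $t$, then $R_{uu'}$ always meets $\chi(t)$. So at most $2c\,\mu(\chi(t))$ edges pass $t$. The ends of these edges form the bags of a tree decomposition of $G$.
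\end{proof}

\noindent{\bf Remark.}
The logarithm in the first sentence of i) is necessary. Let $\HH$ be a cubic expander on $h$ vertices, so that $w=\Theta(h)$, and fix the congestion $c$. Suppose that a cubic graph $G$ on $\{1,\dots,n\}$ is embedded. At most $c$ of its vertices are mapped to any one hyperedge, and shortest paths for its edges have at most $ch$ vertices in total. The map $u\mapsto x_u$, these paths, and the choices of their ends determine $G$. This leaves at most $(3h/2)^n2^{O(h)}$ possibilities, with the constant depending on $c$. There are $n^{(3/2-o(1))n}$ cubic graphs on $\{1,\dots,n\}$ for even $n$, so they can all be embedded only if $n=O(h/\log h)$.

\medskip
Embeddings give reductions in the usual way (compare \cite{Marx,LanFPT}). Relations are represented by lists of tuples.

\begin{corollary}
Fix a hypergraph $\HH$ of submodular width $w\geq2$ and a graph $G$ with at most $w/(C\log w)$ vertices, all of degree between $1$ and $4$. Every binary CSP instance with constraint graph $G$ and domain size $N$ can be transformed into a CSP instance with hypergraph $\HH$ and the same number of solutions. This takes time $O(N^{\alpha})$, where $\alpha$ is an absolute constant and only the hidden factor depends on $\HH$.
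\end{corollary}

\begin{proof}
Take an embedding of congestion at most 72. Give each edge $uu'$ a string of $\ell=2\lceil\log N\rceil$ bits, meant to encode the values of its two ends. Assign each bit to a path, so that a path $P$ receives at most $\lceil\ell\Pr[R_{uu'}=P]\rceil$ bits of this string. The variable $v\in V$ stores a copy of every bit whose path contains $v$. The variables of a hyperedge $y$ then store at most $72\ell+O_{\HH}(1)$ distinct bits.

The relation of $y$ lists the assignments to these bits that pass the following test for every $u$ with $x_u=y$: the strings of the edges at $u$ encode allowed pairs and agree on the value of $u$. All bits of these strings are present in $y$. Since paths are connected, all copies of a bit agree in any solution. Hence the solutions of the two instances are in bijection.
\end{proof}

\section{Approximation}

\subsection{Testing polynomially many distributions}

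The cut number is defined by infinitely many distributions, while Lemma~\ref{lem:net} handles one at a time. A distribution that no cheap cut splits must lie mostly on one side of every cheap cut, as a tangle does. We trap any such distribution in smaller and smaller sets, while keeping the boundary of the trap cheap.

Let $\kappa\geq1$ be an integer. A \emph{$\kappa$-splitter} is a procedure that receives a diffuse distribution and either \emph{fails} or returns a cut of order at most $\kappa$ that splits it.

\begin{lemma}\label{lem:search}
There is an algorithm that makes $m^{O(1)}$ calls to a $\kappa$-splitter and has the following property: if no call fails, then $\cn(\HH)\leq24\kappa/\eps^2$. The distributions it submits have entries of $O(\log(m\kappa))$ bits. Its remaining work is polynomial in the size of $\HH$, in $\log\kappa$, and in the length of the answers.
\end{lemma}

\begin{proof}
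The algorithm stops if a call fails, so assume that none does. For any distribution $\pi$ we can then obtain a \emph{pair for $\pi$}. By this we mean cuts $h_0,h_1$ of order at most $2\kappa$ such that each vanishes on a set of $\pi$-measure at least $\eps$, and $\max\{h_0,h_1\}=1$ on all but at most one hyperedge. Indeed, if $\pi(e)\geq\eps$ for some $e$, let both be the indicator of $E-\{e\}$, which has order at most 1. Otherwise the splitter returns a cut $f$, and we put $h_0=\min\{1,2f\}$ and $h_1=\min\{1,2-2f\}$.

\paragraph{The search tree.}
Let $\eta=\eps/2$ and $Q=12\kappa/\eps$. Each node of the tree holds a cut $g$ and a weighting $s$ that covers it, where $|s|\leq Q$ and the values of $s$ are positive multiples of $1/m$. At the root, $g\equiv1$ and $s\equiv1/m$. A node with $g\equiv0$ is a leaf.

At any other node, obtain a pair $h_0,h_1$ for $s/|s|$, and a pair $h_0',h_1'$ for the uniform distribution on $\{g>0\}$. The node has four children, which hold the cuts
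\[
g_{ij}=\min\Big\{1,\frac{g\,h_i\,h_j'}{1-\eta}\Big\},\qquad i,j\in\{0,1\}.
\]
Applying Lemma~\ref{lem:calc}~ii) twice shows that $gh_ih_j'$ has order at most $(1-\eps)Q+4\kappa\leq Q$. Divide a weighting of this size that covers it by $1-\eta$, and round its values up to positive multiples of $1/m$. The result covers $g_{ij}$ by Lemma~\ref{lem:calc}~i), and its size is at most
\[
\frac{(1-\eps)Q+4\kappa}{1-\eta}+1\leq(1-\eta)Q+6\kappa=Q.
\]
This is the weighting of the child.

Because of the factor $h_j'$, we have $|\{g_{ij}>0\}|\leq(1-\eps)|\{g>0\}|$. So the tree has depth $O(\log m)$ and $m^{O(1)}$ nodes. The rounding bounds the length of the submitted distributions. Each cut in the tree is built from $O(\log m)$ answers, so all numbers have polynomial length.

\paragraph{The bound on the cut number.}
Suppose that some diffuse distribution $\pi^*$ is not split by any cut of order at most $Q/\eta=24\kappa/\eps^2$. Say that a node \emph{traps} $\pi^*$ if its cut satisfies $\pi^*(\{g=1\})>1-\eps$. The root traps $\pi^*$ and no leaf does. We obtain a contradiction by showing that every trapping node has a trapping child.

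At a trapping node, the four sets $\{gh_ih_j'=1\}$ together contain all but at most two hyperedges of $\{g=1\}$. As $\pi^*$ is diffuse, one of them has measure at least $(1-3\eps)/4\geq\eps$. Let $u=gh_ih_j'$ be the corresponding cut, and consider the cut
\[
\max\Big\{0,\frac{u-(1-\eta)}{\eta}\Big\}.
\]
It has order at most $Q/\eta$, so it does not split $\pi^*$. It equals 1 on a set of measure at least $\eps$. Therefore its zero set $\{u\leq1-\eta\}$ has measure less than $\eps$. Outside this set $g_{ij}=1$, so the child holding $g_{ij}$ traps $\pi^*$.
\end{proof}

\subsection{The algorithm}

For a diffuse distribution $\pi$, consider the program
\begin{equation}\label{eq:sdp}
\text{minimize }|s|\quad\text{over spherical metrics $d$ on $E$ with $d(\pi)\geq1/9$ and weightings $s$ covering $d$.}
\end{equation}
It is a semidefinite program of polynomial size in $s$ and the Gram matrix of the vectors $z_e$. Its optimum is at most $\adw(\HH)$ by Lemma~\ref{lem:minimax}. We may require $s\leq2$ without changing the optimum. Orthonormal vectors together with $s\equiv1$ satisfy all nontrivial inequalities with constant slack. Hence the ellipsoid method \cite{GLSbook} finds, in polynomial time, a feasible rational solution whose value exceeds the optimum by at most 1. If we drop the word ``spherical'', then \eqref{eq:sdp} becomes a linear program.

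\begin{theorem}\label{thm:alg}
There is a randomized algorithm that, given an arbitrary hypergraph $\HH$, runs in expected polynomial time and always returns an integer $k\geq2$ such that
\[
k/3\leq\adw(\HH)\leq\subw(\HH)=O\big(k\sqrt{\log k}\big).
\]
There is a deterministic polynomial time algorithm with the same guarantee and $O(k\log k)$ in place of $O(k\sqrt{\log k})$.
\end{theorem}

\begin{proof}
For an integer $k\geq2$, define a splitter as follows. Given $\pi$, solve \eqref{eq:sdp} up to additive error 1. If the solution has value greater than $k$, fail. Otherwise return the cut of Lemma~\ref{lem:net}, which has polynomial length. This is a $\kappa$-splitter with $\kappa=O(k\sqrt{\log k})$.

Run the algorithm of Lemma~\ref{lem:search} for $k=2,3,\dots$, and return the first $k$ for which no call fails. No call can fail once $k\geq\adw(\HH)+1$. So we try at most $m$ values, and the returned one satisfies $k\leq\adw(\HH)+2\leq3\,\adw(\HH)$. For this $k$, Lemmata~\ref{lem:search} and~\ref{lem:upper} give $\subw(\HH)=O(\kappa)$.

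The deterministic algorithm uses the linear program and the first part of Lemma~\ref{lem:net}, so that $\kappa=O(k\log k)$.
\end{proof}

Finally, the decompositions themselves can be constructed. Suppose that a cost function $b$ with rational values is given by an oracle. The recursion of Lemma~\ref{lem:upper} has at most $|V|$ steps. Each needs at most one cut, which \eqref{eq:sdp} and Lemma~\ref{lem:net} provide, and in Lemma~\ref{lem:round} only the values of this cut have to be tried as thresholds. Thus in expected polynomial time we obtain a tree decomposition whose bags have $b$-value $O(k\sqrt{\log(2k)})$, where $k=\adw(\HH)$.

\begin{thebibliography}{99}
\small

\bibitem{PANDA} M.~Abo Khamis, H.~Q. Ngo, and D.~Suciu. What do Shannon-type inequalities, submodular width, and disjunctive Datalog have to do with one another? PODS 2017.

\bibitem{ARV} S.~Arora, S.~Rao, and U.~Vazirani. Expander flows, geometric embeddings and graph partitioning. \emph{J. ACM} 56(2), 2009.

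\bibitem{Bonnet} \'E.~Bonnet. Constant-factor hardness of treewidth and related parameters. arXiv:2612.04558, 2026.

\bibitem{BG} K.~Bringmann and E.~Gorbachev. Separations between submodular-like graph widths. arXiv:2611.17307, 2026.

\bibitem{CK} L.~S. Chandran and T.~Kavitha. The treewidth and pathwidth of hypercubes. \emph{Discrete Math.} 306(3), 2006.

\bibitem{CKS} C.~Chekuri, S.~Khanna, and F.~B. Shepherd. Multicommodity flow, well-linked terminals, and routing problems. STOC 2005.

\bibitem{FHL} U.~Feige, M.~Hajiaghayi, and J.~R. Lee. Improved approximation algorithms for minimum weight vertex separators. \emph{SIAM J. Comput.} 38(2), 2008.

\bibitem{FGT} F.~V. Fomin, P.~A. Golovach, and D.~M. Thilikos. Approximating acyclicity parameters of sparse hypergraphs. STACS 2009.

\bibitem{GLS} G.~Gottlob, N.~Leone, and F.~Scarcello. Hypertree decompositions and tractable queries. \emph{J. Comput. Syst. Sci.} 64(3), 2002.

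\bibitem{GM} M.~Grohe and D.~Marx. Constraint solving via fractional edge covers. \emph{ACM Trans. Algorithms} 11(1), 2014.

\bibitem{GLSbook} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem{KLSSX} V.~Korchemna, D.~Lokshtanov, S.~Saurabh, V.~Surianarayanan, and J.~Xue. Efficient approximation of fractional hypertree width. FOCS 2024.

\bibitem{LanCuts} M.~Lanzinger. Cuts and gauges for submodular width. arXiv:2604.22663, 2026.

\bibitem{LanFPT} M.~Lanzinger. FPT iff PTIME for homomorphism problems on sparse-incidence and bounded-independence patterns. arXiv:2609.21840, 2026.

\bibitem{LMS} M.~Lanzinger, T.~C. Merkl, and D.~Suciu. Separating notions of graph width: the adaptive, normal, linear, entropic, and submodular width. arXiv:2609.40018, 2026.

\bibitem{LR} T.~Leighton and S.~Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. \emph{J. ACM} 46(6), 1999.

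\bibitem{MarxApprox} D.~Marx. Approximating fractional hypertree width. \emph{ACM Trans. Algorithms} 6(2), 2010.

\bibitem{MarxTruth} D.~Marx. Tractable structures for constraint satisfaction with truth tables. \emph{Theory Comput. Syst.} 48(3), 2011.

\bibitem{Marx} D.~Marx. Tractable hypergraph properties for constraint satisfaction and conjunctive queries. \emph{J. ACM} 60(6), 2013.

\bibitem{RS} N.~Robertson and P.~D. Seymour. Graph minors. XIII. The disjoint paths problem. \emph{J. Combin. Theory Ser. B} 63(1), 1995.

\bibitem{Valiant} L.~G. Valiant. A scheme for fast parallel communication. \emph{SIAM J. Comput.} 11(2), 1982.

\end{thebibliography}

\end{document}
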